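\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Con}[Thm]{Conjecture}
\newtheorem{Fact}[Thm]{Fact}
\newtheorem*{MThm}{Main Theorem}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\bi{\mathbf i}\def\w{\omega}\def\L{\Lambda}\def\l{\lambda}\def\g{\mathfrak g}
\def\cS{\mathcal S}\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cG{\mathcal G}
\def\cQ{\mathcal Q}\def\cR{\mathcal R}\def\cX{\mathcal X}\def\cP{\mathcal P}\def\cU{\mathcal U}
\def\bD{\mathbf D}\def\tA{\widetilde A}\def\tB{\widetilde B}\def\tX{\widetilde X}
\def\hox{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
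\DeclareMathOperator{\Sol}{Sol}\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}
\title[Modular duality is an equivalence of categories]{Modular duality of quantum tori and cluster varieties is an equivalence of categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a quantum torus in $2n$ variables with $q=e^{\pi\bi b^2}$, where $\Re b>0$ and $b^2\notin\Q$, and let $\tA$ be its modular dual. We prove that taking distributional solutions in the representation of the modular double is an anti-equivalence between holonomic $A$-modules and holonomic $\tA$-modules. In particular, the category of holonomic $q$-difference systems in any number of variables depends only on the $GL_2(\Z)$-orbit of $b^2$, even when $|q|=1$. For real $b$, we show that a quantum cluster algebra of full rank and its Langlands dual are exactly each other's commutants on the Schwartz space, and we extend the equivalence to sink-recurrent cluster varieties. These include the double Bruhat cells of all types and the positive representations of $\cU_q(\mathfrak{sl}(2,\R))$.
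\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The relation $UV=q^2VU$, with $q=e^{\pi\bi b^2}$, is represented on $L^2(\R)$ by $U=e^{2\pi bx}$ and $V=e^{2\pi bp}$. Faddeev \cite{Fa1,Fa2} noticed that replacing $b$ by $b^{-1}$ gives a second pair of operators. They satisfy the same relation with $\widetilde q=e^{\pi\bi b^{-2}}$ and commute with the first pair. The tensor product of the two algebras is the \emph{modular double}, which is now a basic feature of split real quantum groups and of quantum Teichm\"uller theory.

\subsection{Modular duality}
The positive representations $\cP_\l$ of $\cU_q(\g_\R)$ were constructed by Ponsot and Teschner \cite{PT} in rank one, by Frenkel and Ip \cite{FI} in type $A$, and by Ip \cite{Ip1} in simply-laced type. Ip realizes them by embedding a modified quantum group into a quantum torus, and he shows that the commutant \emph{contains} the Langlands dual quantum group with parameter $\widetilde q$. More generally, the quantized algebra of a cluster Poisson variety and its Langlands dual act on a common Schwartz space \cite{FG}. Goncharov and Shen \cite[Section 1]{GS} suggest that this bimodule should be the kernel of an analytic Langlands correspondence. This raises two questions.
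\begin{itemize}
\item[(i)] Is each half of the modular double \emph{equal} to the commutant of the other?
\item[(ii)] Does the bimodule match the representations of one half with those of the other?
\end{itemize}
Von Neumann algebras do not help here, since for real $b$ the spectral projections of $U$ and $V$ already generate all bounded operators. We answer both questions for all quantum tori and for a large class of cluster varieties.

\subsection{Main results}
Let $\L$ be a lattice of rank $2n$ with a rational symplectic form, and let $\L^\vee$ be the dual lattice. Let $A$ be the quantum torus of $\L$ with parameter $b$, and $\tA$ that of $\L^\vee$ with parameter $b^{-1}$. They act, commuting with each other, on a space $\cS$ of entire test functions and on a space $\cS'\supset L^2(\R^n)$ of distributions of exponential type. A finitely generated module is \emph{holonomic} if its Gelfand--Kirillov dimension is at most $n$. Such a module is a maximally overdetermined linear system of $q$-difference equations in $n$ variables.

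\begin{MThm}
Let $\Re b>0$ and $b^2\notin\Q$. For every holonomic $A$-module $M$, the space of solutions
$$\Sol(M):=\Hom_A(M,\cS')$$
is a holonomic $\tA$-module, and $\Ext^j_A(M,\cS')=0$ for $j>0$. The evaluation map $M\to\Hom_{\tA}(\Sol(M),\cS')$ is an isomorphism. Thus $\Sol$ is an anti-equivalence between the two categories of holonomic modules.
\end{MThm}

No Diophantine condition is imposed when $|q|=1$. The quantum dilogarithm is characterized by one difference equation in $b$ and one in $b^{-1}$. The first part of the next statement says that every irreducible holonomic system behaves in this way.

\begin{Cor}\label{cor}
\textup{(a)} For each simple holonomic $A$-module $M$ there is a unique simple $\tA$-module $\widetilde M$ with $\Hom_{A\otimes\tA}(M\otimes\widetilde M,\cS')\ne0$. It is holonomic, and this space is one-dimensional.

\textup{(b)} For $\tau\in\C\setminus\Q$, let $A_\tau$ be the tensor product of $n$ quantum tori with relation $UV=e^{2\pi\bi\tau}VU$. Up to equivalence, the category of holonomic $A_\tau$-modules depends only on the $GL_2(\Z)$-orbit of $\tau$.
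\end{Cor}

The proof has two parts. The first is a topological Morita equivalence (Theorem \ref{morita}), which holds for all modules but does not preserve finite generation. The second is a finiteness theorem for holonomic systems (Theorem \ref{finite}). Together they force holonomic modules to correspond to holonomic modules.

Now let $b$ be real. To a seed of full rank (Definition \ref{seed}) we attach the algebra $B$ of universally Laurent elements, its Langlands dual $\tB$, the Schwartz space $\cS_\cX$ and the distribution space $\cS'_\cX$.

\begin{Thm}\label{commutant}
The continuous endomorphisms of $\cS_\cX$ commuting with $B$ are exactly the elements of $\tB$, and vice versa.
\end{Thm}

A finitely generated $B$-module is called holonomic if its localization to every cluster torus is holonomic.

\begin{Thm}\label{cluster}
If the seed is sink-recurrent, then the Main Theorem holds with $A,\tA,\cS'$ replaced by $B,\tB,\cS'_\cX$.
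\end{Thm}

Sink-recurrent quivers include acyclic quivers and the quivers of braid varieties in all finite types \cite{GLSS}. Among the latter are those of double Bruhat cells, and in particular the basic quivers from which the positive representations are glued \cite{Ip2}. In rank one we reach the quantum group itself.

\begin{Cor}\label{sl2}
For $\l\in\R$, let $\cU_{q,\l}$ be the quotient of $\cU_q(\mathfrak{sl}_2)$ by the central character of $\cP_\l$, and let $\cU_{\widetilde q,\l}$ be its modular dual. On the Schwartz space of $\cP_\l$ these algebras are each other's commutants. Taking solutions in the distribution space of $\cP_\l$ is an anti-equivalence between their categories of modules of finite length.
\end{Cor}

\subsection{Earlier work and future directions}
For unitary generators, the duality between the tori of $\L$ and $\L^\vee$ is the Morita equivalence of Connes and Rieffel \cite{Ri}. For $n=1$ and $|q|\ne1$, the analytic classification of $q$-difference equations \cite{RSZ} is expressed through the elliptic curve $\C^*/q^{2\Z}$. In that case the Riemann--Hilbert correspondence of Kontsevich and Soibelman (see \cite{KS}) already accounts for Corollary \ref{cor}(b), and they have proposed a version in higher dimension. For $|q|=1$ the local analytic theory meets small denominators \cite{DV}. Garoufalidis and Wheeler \cite{GW} study a related modularity property of particular $q$-holonomic modules. To our knowledge, the Main Theorem is new for real $b$ already when $n=1$, and Corollary \ref{cor}(b) is new for all $\tau$ when $n>1$.

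Several ideas are borrowed. The use of compact restriction maps goes back to Cartan, Serre and Schwartz, and to Kashiwara's constructibility theorem \cite{Ka}. Recovering a module from its topologized solutions follows the spirit of \cite{PS}. Our compactification is a noncommutative form of Tevelev's \cite{Te}, and the polynomials of Lemma \ref{bfun} are $q$-analogues of Bernstein--Sato polynomials, as in \cite{Sab}. The covering argument of Section \ref{sec:cluster} adapts Muller's \cite{Mu}.

On the side of quantum groups, the tensor product decomposition in type $A$ is studied in \cite{SS}, and the identification of quantum groups with Weyl group invariants in cluster algebras in \cite{Sh}. For $\g$ of higher rank and a \emph{fixed} $\l$, our results apply to the quantum torus containing $\cU_q(\g)$, but not to $\cU_q(\g)$ itself. We leave this case open.

\begin{Con}\label{con}
For every simple $\g$ and regular real $\l$, Corollary \ref{sl2} holds for suitable forms of $\cU_q(\g)$ and $\cU_{\widetilde q}({}^L\g)$, with modules of finite length replaced by holonomic modules.
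\end{Con}

\subsection{Organization of the paper}
Section \ref{sec:def} defines the modular double and a scale of weighted spaces. Section \ref{sec:morita} proves the Morita equivalence and Section \ref{sec:finite} the finiteness theorem. The Main Theorem follows in Section \ref{sec:main}. Section \ref{sec:dilog} treats changes of chart by the quantum dilogarithm, and Section \ref{sec:cluster} proves Theorems \ref{commutant} and \ref{cluster}. Section \ref{sec:pos} returns to positive representations.

\section{Definition of the modular double and weighted spaces}\label{sec:def}

Throughout, $\bi=\sqrt{-1}$, $b':=\Re b>0$, $b^2\notin\Q$ and $q^x:=e^{\pi\bi b^2x}$. Let $(V,\w)$ be a real symplectic space of dimension $2n$, and let $\L\subset V$ be a lattice on which $\w$ is rational. Put $\L^\vee=\{\mu\in V:\w(\mu,\L)\subset\Z\}$.

\begin{Def}
The algebra $A$ has basis $X^\l$, $\l\in\L$, with $X^\l X^\mu=q^{\w(\l,\mu)}X^{\l+\mu}$. The algebra $\tA$, with basis $\tX^\mu$, is defined in the same way from $(\L^\vee,b^{-1})$.
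\end{Def}

Fix a basis of $\L$. Let $A_{(j)}$ be the span of the $X^\l$ whose coordinates are nonnegative with sum at most $j$. A finitely generated module $M$ is holonomic exactly when $\dim A_{(j)}v=O(j^n)$ for all $v\in M$. We use the following standard facts \cite{MP,Br,Sab,ASZ}.

\begin{Fact}\label{fact}
\textup{(a)} $A$ is a Noetherian domain of global dimension $n$.

\textup{(b)} Holonomic modules are closed under subquotients and extensions, and have finite length. By Dixmier's form of Schur's lemma, their endomorphism algebras are finite-dimensional.

\textup{(c)} A finitely generated module $M$ is holonomic if and only if $\Ext^j_A(M,A)=0$ for $j<n$. The functor $\mathbb D=\Ext^n_A(-,A)$ is a duality between left and right holonomic modules.
\end{Fact}

We work in the Fock model. Identify $V$ with $\C^n$ so that $\w(u,z)=\Im(u\cdot\bar z)$. For $u\in V$ put $\hat u=\frac{\bi}2(\bar u\cdot z-\pi^{-1}u\cdot\partial_z)$, acting on entire functions. Then $[\hat u,\hat v]=\frac{\bi}{2\pi}\w(u,v)$, and for $\beta,\beta'\in\C$,
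\begin{align}
(e^{2\pi\beta\hat u}f)(z)&=e^{\pi\bi\beta\bar u\cdot z+\pi\beta^2|u|^2/2}f(z-\bi\beta u),\label{weyl}\\
e^{2\pi\beta\hat u}e^{2\pi\beta'\hat v}&=e^{2\pi\bi\beta\beta'\w(u,v)}e^{2\pi\beta'\hat v}e^{2\pi\beta\hat u}.\label{comm}
\end{align}
Hence $X^\l=e^{2\pi b\hat\l}$ and $\tX^\mu=e^{2\pi b^{-1}\hat\mu}$ define commuting actions of $A$ and $\tA$.

\begin{Def}
Write $f^\natural(z)=f(z)e^{-\pi|z|^2/2}$. For a Lipschitz function $\psi:V\to\R$, let $\cL[\psi]$ be the Hilbert space of measurable $f$ with $\|f\|_\psi:=\|e^{-2\pi\psi}f^\natural\|_{L^2}<\infty$. Let $\cH[\psi]$ be its subspace of entire functions. Put
$$\cH=\cH[0],\qquad \cS=\bigcap_{R>0}\cH[-R|z|],\qquad \cS'=\bigcup_{R>0}\cH[R|z|].$$
\end{Def}

\begin{Lem}\label{spaces}
\textup{(a)} The Bergman projection $\Pi$ is a bounded projection of every $\cL[\psi]$ onto $\cH[\psi]$, and $\cS$ is dense in $\cH[\psi]$.

\textup{(b)} If $\psi'-\psi\to+\infty$ at infinity, the inclusion $\cH[\psi]\subset\cH[\psi']$ is compact.

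\textup{(c)} $e^{2\pi\beta\hat u}$ is an isomorphism from $\cH[\psi]$ onto $\cH[\psi+\Re(\beta)\,\w(u,\cdot)]$.

\textup{(d)} If $\psi(z+su)=\psi(z)+s\gamma$ for all real $s$, then $\|e^{2\pi\bi s\hat u}f\|_\psi=e^{2\pi s\gamma}\|f\|_\psi$.
\end{Lem}

\begin{proof}
In terms of $f^\natural$, the kernel of $\Pi$ has modulus $e^{-\pi|z-z'|^2/2}$. So $\Pi$ is bounded by Schur's test, and it maps compactly supported functions into $\cS$. This gives (a), and (b) follows from Montel's theorem. Parts (c) and (d) follow from the identity
$$|(e^{2\pi\beta\hat u}f)^\natural(z)|=e^{2\pi\Re(\beta)\w(u,z)+\pi(\Re\beta)^2|u|^2}\,|f^\natural(z-\bi\beta u)|,$$
which is a consequence of \eqref{weyl}.
\end{proof}

For real $\beta$, the operator $e^{2\pi\beta\hat u}$ on $\{f\in\cH:e^{2\pi\beta\hat u}f\in\cH\}$ is the usual positive self-adjoint operator, and $\cS$ is a core for it. The space $\cS$ is the common domain of all these operators. In any Schr\"odinger model $\cH\simeq L^2(\R^n)$ it is therefore the Gelfand--Shilov space $\cS(\R^n)$ of entire functions with
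$$\sup_{|\Im x|\le R}e^{R|x|}|f(x)|<\infty\qquad\text{for all }R.$$
This is a nuclear Fr\'echet space. It is stable under linear substitutions and partial Fourier transforms, and $\cS(\R^{n+n'})=\cS(\R^n)\hox\cS(\R^{n'})$; see \cite{GZ}.

The space $\cS'$ is the antidual of $\cS$. We write $\cS^*$ for the linear dual, a right $A\otimes\tA$-module by transposition. It is the space $\cS'$ attached to $(V,-\w)$. Thus every statement below has a version with left and right exchanged, and a version with $(\L,b)$ and $(\L^\vee,b^{-1})$ exchanged.

\section{The commutant of the quantum torus}\label{sec:morita}

A \emph{DFN space} is the strong dual of a nuclear Fr\'echet space. Examples are $\cS'$, $\cS^*$, and any space of countable dimension with its finest locally convex topology. The completed tensor product of DFN spaces commutes with countable direct sums and preserves algebraically exact complexes \cite{Gr}.

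A DFN $A$-module is a DFN space on which $A$ acts by continuous operators. Let $\bD(A)$ be the homotopy category of bounded complexes of DFN left $A$-modules, modulo the algebraically acyclic complexes. Define $\bD(\tA^{op})$ in the same way for right $\tA$-modules.

If $N$ is a right and $L$ a left DFN $A$-module, the group $\L$ acts on $N\hox L$ by $v\otimes v'\mapsto vX^{-\l}\otimes X^\l v'$. Let $N\boxtimes_AL$ be the Koszul complex of this action for a basis of $\L$, placed in degrees $[-2n,0]$. Its cohomology in degree $-2n$ is the space of invariants. The complex $A\boxtimes_AA$ is a free bimodule resolution of $A$. So $N\boxtimes_AL$ computes $N\otimes^L_AL$ whenever one factor has countable dimension.

\begin{Prop}\label{diag}
Identify $\cS^*\hox\cS'$ with the space of continuous operators $\cS\to\cS'$. The inclusion of $A$ in this space induces a quasi-isomorphism of $A$-bimodules
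$$A[2n]\longrightarrow\cS^*\boxtimes_{\tA}\cS'.$$
In particular, the continuous operators $\cS\to\cS'$ commuting with $\tA$ are exactly the elements of $A$.
\end{Prop}

\begin{proof}
Write an operator as $\int_V\varphi(u)e^{2\pi\bi\hat u}du$. In a Schr\"odinger model its kernel is obtained from $\varphi$ by a linear substitution and a partial Fourier transform. This identifies $\cS^*\hox\cS'$ with $\cS^*(\R^{2n})$.

By \eqref{comm}, conjugation by $\tX^\mu$ multiplies $\varphi$ by $e^{-2\pi\w(\mu,u)/b}$. Take coordinates $y_j=\w(\mu_j,u)$ for a basis $\mu_j$ of $\L^\vee$. The Koszul complex becomes the completed tensor product of $2n$ copies of
\begin{equation}\label{one}
\cS^*(\R)\xrightarrow{\ g\ }\cS^*(\R),\qquad g(y)=e^{-2\pi y/b}-1 .
\end{equation}

The zeros $\bi bk$, $k\in\Z$, of $g$ are simple, and only finitely many lie in each horizontal strip. Away from them $g$ is bounded below on such a strip. So multiplication by $g$ is a topological embedding of $\cS(\R)$ into itself, and \eqref{one} is surjective by the Hahn--Banach theorem.

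Let $\varphi$ lie in the kernel, and suppose that it is continuous for the seminorm with index $R$. Let $f\in\cS(\R)$ vanish at the zeros of $g$ in $|\Im y|\le R+1$. Then $f/g$ is holomorphic on that strip and decays faster than any exponential. Its convolutions $f_i$ with narrow Gaussians lie in $\cS(\R)$, and $gf_i\to f$ in the given seminorm. Hence $\varphi(f)=0$. So the kernel of \eqref{one} consists of the finite combinations of the $\delta_{\bi bk}$.

By exactness of $\hox$, the Koszul complex has cohomology only in degree $-2n$, with basis the delta functions at the points $u=\bi b\l$, $\l\in\L$. These are the operators $X^{-\l}$.
\end{proof}

\begin{Thm}\label{morita}
The functors
$$\Psi(L)=\cS^*\boxtimes_AL\,[-n],\qquad\Psi'(N)=N\boxtimes_{\tA}\cS'\,[-n]$$
are mutually inverse equivalences between $\bD(A)$ and $\bD(\tA^{op})$.
\end{Thm}

\begin{proof}
Both functors preserve acyclic complexes. By Proposition \ref{diag} there are natural quasi-isomorphisms
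$$\Psi'\Psi(L)=(\cS^*\boxtimes_{\tA}\cS')\boxtimes_AL\,[-2n]\longleftarrow A\boxtimes_AL\longrightarrow L .$$
The other composition is symmetric.
\end{proof}

\section{Finiteness of the space of solutions}\label{sec:finite}

\begin{Thm}\label{finite}
If $M$ is holonomic, then each $\Ext^j_A(M,\cS')$ has at most countable dimension.
\end{Thm}

Since $M$ has finite length, we may assume $M=A/\mathfrak a$ for a left ideal $\mathfrak a$. We shall write the complex computing these groups as a union of complexes of Hilbert spaces, indexed by piecewise linear weights. We then show that a small generic change of weight does not affect cohomology.

\subsection{A compactification}

\begin{Lem}\label{fan}
There is a complete simplicial rational fan in $V$ with the following property. For each cone $\sigma$ there are sets $\mathcal B_j\subset\L$ of size $O(j^n)$ such that every $X^\l\in A_{(j)}$ is congruent modulo $\mathfrak a$ to a combination of monomials $X^\mu$ with $\mu\in\mathcal B_j$ and $\w(\mu,z)\le\w(\l,z)$ for all $z\in\sigma$.
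\end{Lem}

\begin{proof}
The ring $\bigoplus_jA_{(j)}$ is a skew polynomial ring in $2n+1$ variables, with graded left ideal $\mathfrak a^h=\bigoplus_j(\mathfrak a\cap A_{(j)})$. For $z\in V$, order the monomials of each degree by $\w(\l,z)$, breaking ties lexicographically. Let $\mathfrak j_z$ be the monomial ideal of leading monomials of $\mathfrak a^h$. All the $\mathfrak j_z$ have the same Hilbert function, so they form an antichain. Hence there are only finitely many of them \cite{Mac}.

Fix one, $\mathfrak j$, and let $\mathcal B_j$ index the monomials of degree $j$ outside it. They form a basis of $A_{(j)}/(\mathfrak a\cap A_{(j)})$, so $|\mathcal B_j|=O(j^n)$. Expand each minimal generator $X^\l$ of $\mathfrak j$ in this basis. The inequalities $\w(\mu,z)\le\w(\l,z)$, over all $X^\mu$ occurring in these expansions, define a closed rational polyhedral cone $C_{\mathfrak j}$. It contains every $z$ with $\mathfrak j_z=\mathfrak j$, so these cones cover $V$.

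Repeated reduction by the generators gives the required congruences for all $z\in C_{\mathfrak j}$ at once. Now take a simplicial fan refining the arrangement of all the hyperplanes used above. Each of its cones lies in some $C_{\mathfrak j}$.
\end{proof}

Choose generators $w_1,\dots,w_m\in\L\cap\L^\vee$ of the rays of this fan. We identify a cone with the set of indices of its rays. Let $\delta_\rho$ be the standard basis of $\Z^m$. Grade the polynomial ring $\cR=A[t_1,\dots,t_m]$ by
$$\deg X^\l=(\w(\l,w_\rho))_{\rho}\in\Z^m,\qquad\deg t_\rho=\delta_\rho .$$
It is Noetherian of finite global dimension. Let
$$\overline M=\bigoplus_{k\in\Z^m}\operatorname{span}\{X^\l\cdot1\in M:\deg X^\l\le k\},$$
with $t_\rho$ acting by the inclusions. This is a cyclic graded $\cR$-module. Fix a bounded resolution $F$ of $\overline M$ by finitely generated graded projective modules.

For a set of indices $\sigma$ and a graded $\cR$-module $L$, let $L_\sigma$ be obtained by setting $t_j=1$ for $j\notin\sigma$. It is a $\Z^\sigma$-graded $A[t_\sigma]$-module, where $t_\sigma=(t_\rho)_{\rho\in\sigma}$. Its graded pieces are the direct limits of those of $L$ in the directions $j\notin\sigma$. So the functor $L\mapsto L_\sigma$ is exact, and $\overline M_\emptyset=M$.

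On any $\Z^\sigma$-graded $A$-module and for $\rho\in\sigma$, define
$$\theta_\rho=q^{2k_\rho}X^{w_\rho}\quad\text{on the part of degree }k.$$
Since $X^{w_\rho}X^\l=q^{-2\w(\l,w_\rho)}X^\l X^{w_\rho}$, this is an $A$-linear automorphism. It preserves degrees if $\sigma$ is isotropic.

\begin{Lem}\label{bfun}
There is a polynomial $p$ with $p(0)\ne0$ with the following property. Let $\sigma$ be a cone and let $N$ be a homology group of the Koszul complex $\Kos(t_\sigma;\overline M_\sigma)$. Then $p(\theta_\rho)N=0$ for all $\rho\in\sigma$. If $\sigma$ is not isotropic, then $N=0$.
\end{Lem}

\begin{proof}
Let $\mathfrak t$ be the ideal generated by $t_\sigma$. The congruences of Lemma \ref{fan} give relations in $\overline M_\sigma$ of the form
$$X^\l\cdot1=\sum_{\mu\in\mathcal B_j}c_\mu\,t^{\deg X^\l-\deg X^\mu}X^\mu\cdot1$$
with nonnegative exponents. So in $\overline M_\sigma/\mathfrak t\overline M_\sigma$ the space $A_{(j)}\cdot1$ has dimension $O(j^n)$, and this cyclic module is holonomic. Hence so is $\overline M_\sigma/\mathfrak t^l\overline M_\sigma$ for every $l$.

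The module $N$ is a subquotient of a finite sum of copies of $\overline M_\sigma$, and it is killed by $\mathfrak t$. By the Artin--Rees lemma for the centrally generated ideal $\mathfrak t$, it is a subquotient of a finite sum of copies of some $\overline M_\sigma/\mathfrak t^l\overline M_\sigma$. Thus $N$ is holonomic and $\End_A(N)$ is finite-dimensional. The automorphisms $\theta_\rho$ are therefore algebraic, and only finitely many $N$ and $\rho$ occur. This gives $p$.

Finally, $\theta_{\rho'}\theta_\rho=q^{2\w(w_\rho,w_{\rho'})}\theta_\rho\theta_{\rho'}$. If $\w(w_\rho,w_{\rho'})\ne0$, this factor is not a root of unity. Taking determinants in the regular representation of $\End_A(N)$ gives $N=0$.
\end{proof}

\subsection{Moving the weight}

For $a\in\R^m$, let $\psi_a$ be the function that is linear on each cone and has $\psi_a(w_\rho)=b'a_\rho$. By Lemma \ref{spaces}(c),
$$\mathbb H_a=\bigoplus_{k\in\Z^m}\cH[\psi_{a+k}]$$
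is a graded $\cR$-module, with $t_\rho$ acting by the inclusions. Let $C(a)$ be the complex of $\cR$-linear maps $F\to\mathbb H_a$ of degree zero. Its terms are complemented subspaces of finite sums of spaces $\cH[\psi_{a+k}]$, so it is a bounded complex of Hilbert spaces. As all coordinates of $a$ tend to $+\infty$,
\begin{equation}\label{limit}
\varinjlim H^j(C(a))=H^j(\Hom_A(F_\emptyset,\cS'))=\Ext^j_A(M,\cS').
\end{equation}

The analytic input is the following lemma.

\begin{Lem}\label{resolvent}
Let $\sigma$ be an isotropic cone and $w=w_\rho$ one of its rays. Put $d(z)=\dist(z,\sigma+\R w)$, and for a linear function $\ell$ put $\cG(\ell)=\bigcup_R\cH[\ell+Rd]$. Let $\ell(w)\le\ell'(w)$ and $c\ne0$. Suppose that $e^{2\pi b\xi}\neq c$ on the strip $-\ell'(w)\le\Im\xi\le-\ell(w)$. Then $X^w-c$ is bijective on $\cG(\ell')/(\cG(\ell')\cap\cG(\ell))$.
\end{Lem}

\begin{proof}
By isotropy, $|\w(w,\cdot)|$ is bounded by a multiple of $d$. So $e^{\pm\pi b\hat w}$ preserves $\cG(\ell)$ and $\cG(\ell')$. It suffices to invert $D=e^{\pi b\hat w}-ce^{-\pi b\hat w}$ on both spaces by the same formula.

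The function $(e^{\pi b\xi}-ce^{-\pi b\xi})^{-1}$ is holomorphic near the strip and decays exponentially on it. So it equals $\int r(s)e^{2\pi\bi s\xi}ds$ there, with $r(s)e^{2\pi s\gamma}$ integrable for $\gamma=\ell(w)$ and $\gamma=\ell'(w)$. By Lemma \ref{spaces}(d), the integral $D'=\int r(s)e^{2\pi\bi s\hat w}ds$ defines a bounded operator on each $\cH[\ell+Rd]$ and each $\cH[\ell'+Rd]$.

Write $\ell=\w(u,\cdot)$. Conjugation by $e^{2\pi\hat u}$ replaces $\ell$ by $0$ and $\hat w$ by $\hat w-\bi\ell(w)$. After this conjugation, $DD'=D'D=1$ holds on $\cS$ by the spectral theorem in $\cH$, and on $\cH[Rd]$ by density. The same argument applies to $\ell'$.
\end{proof}

Call $x\in\R$ \emph{critical} if $p(e^{2\pi b\xi})=0$ for some $\xi$ with $\Im\xi=-b'x$. Since $\Re(b^{-1})>0$, the critical values form finitely many arithmetic progressions.

\begin{Prop}\label{move}
Let $0<\epsilon\le1$, and suppose that $[a_\rho,a_\rho+\epsilon]$ contains no critical value. Then $C(a)\to C(a+\epsilon\delta_\rho)$ is a quasi-isomorphism.
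\end{Prop}

\begin{proof}
The module $\cQ=\mathbb H_{a+\epsilon\delta_\rho}/\mathbb H_a$ is killed by $t_\rho$. Let $E$ be the direct sum, over all $k$ with $k_\rho=0$, of the complexes of maps $F\to\cQ$ of degree $k$. It is a complex of $\C[t_j:j\ne\rho]$-modules, and it suffices to show that it is acyclic.

A complex of $\C[t]$-modules is acyclic as soon as the cone of $t$ and the localization at $t$ are acyclic. So it suffices to prove that
$$E_I=\Kos(t_I;E)[t_J^{-1}]$$
is acyclic for each partition $I\sqcup J$ of the indices different from $\rho$. Put $\sigma=I\cup\{\rho\}$.

We use one device twice. If $\cH[\psi]$ is replaced by $\cL[\psi]$ in the definitions, the original spaces become retracts of the new ones through $\Pi$, compatibly with all inclusions. The new spaces split according to any finite measurable partition of $V$.

\emph{Case 1: $\sigma$ is not a cone.} As a $\C[t_1,\dots,t_m]$-module, $\cQ$ is a retract of $\bigoplus_\tau\cQ^\tau$. Here $\tau$ runs over the maximal cones, and $\cQ^\tau$ is formed from measurable functions supported in $\tau$. If $\rho\notin\tau$, then $\cQ^\tau=0$. Otherwise some $j\in I$ is not in $\tau$, and $t_j$ is bijective on $\cQ^\tau$. So $\Kos(t_I;\cQ)$ is acyclic, and hence so is $E_I$.

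In the remaining cases put $P=\Kos(t_I;F_\sigma/t_\rho F_\sigma)$. This is a bounded complex of graded projective $A[t_I]$-modules, with the same homology as $\Kos(t_\sigma;\overline M_\sigma)$. By self-duality of the Koszul complex, each graded piece of $E_I$ is, up to shift, the complex of maps $P\to\cQ_\sigma$ of some degree $k$ with $k_\rho=0$.

\emph{Case 2: $\sigma$ is a cone that is not isotropic.} By Lemma \ref{bfun}, $P$ is acyclic, hence contractible.

\emph{Case 3: $\sigma$ is an isotropic cone.} Now $\theta_\rho$ is a degree-preserving endomorphism of both $P$ and $\cQ_\sigma$, and it commutes with the maps under consideration. As $p(\theta_\rho)$ kills the homology of $P$, a power of it is null-homotopic on $P$. It remains to show that $\theta_\rho-c$ is bijective on $\cQ_\sigma$ for every root $c$ of $p$.

Fix $k\in\Z^\sigma$. Choose linear functions $\ell$ and $y$ with
$$\ell(w_j)=b'(a_j+k_j)\ \ (j\in\sigma),\qquad y(w_\rho)=b',\qquad y(w_j)=0\ \ (j\in I).$$
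Put $\ell'=\ell+\epsilon y$. The function $\sum_{j\in J}\psi_{\delta_j}$ is comparable to $\dist(\cdot,\sigma)$. So the part of $\cQ_\sigma$ of degree $k$ is $\cH_\sigma(\ell')/\cH_\sigma(\ell)$, where $\cH_\sigma(\ell)=\bigcup_R\cH[\ell+R\dist(\cdot,\sigma)]$.

The function $\dist(\cdot,\sigma)$ is also comparable to $d+\max(0,-y)$. It follows that the natural map
$$\cG(\ell')/(\cG(\ell')\cap\cG(\ell))\longrightarrow\cH_\sigma(\ell')/\cH_\sigma(\ell)$$
is an isomorphism. Indeed, for measurable functions supported in $\{y\ge0\}$ the two sides agree, and for those supported in $\{y<0\}$ both vanish.

In degree $k$ we have $\theta_\rho-c=q^{2k_\rho}(X^{w_\rho}-q^{-2k_\rho}c)$. If $e^{2\pi b\xi}=q^{-2k_\rho}c$, then $e^{2\pi b(\xi+\bi bk_\rho)}=c$. Therefore $-\Im(\xi)/b'-k_\rho$ is critical, and $\xi$ lies outside the strip of Lemma \ref{resolvent}. That lemma completes the proof.
\end{proof}

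\begin{proof}[Proof of Theorem \ref{finite}]
Choose $x$ and $0<\epsilon\le1$ such that $[x,x+\epsilon]$ contains no critical value. Put $a=(x,\dots,x)$ and $a'=(x+\epsilon,\dots,x+\epsilon)$. By Proposition \ref{move}, applied $m$ times, the inclusion $\iota:C(a)\to C(a')$ is a quasi-isomorphism. By Lemma \ref{spaces}(b) it is compact.

Write $Z^j$ for cocycles and $\partial$ for the differential. The map $(\iota,\partial):Z^j(a)\oplus C^{j-1}(a')\to Z^j(a')$ is surjective. So its compact perturbation $(0,\partial)$ has image of finite codimension, that is, $H^j(C(a'))$ is finite-dimensional. Since $x$ can be taken arbitrarily large, \eqref{limit} proves the theorem.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

We give modules of countable dimension their finest topology. Let $P$ be a bounded complex of countably generated projective modules. Every linear map out of $P$ is continuous, so morphisms from $P$ in $\bD(A)$ or $\bD(\tA^{op})$ are the same as in the algebraic derived category. By Fact \ref{fact}(a), every object whose cohomology has countable dimension is isomorphic to such a $P$. In particular, holonomic modules form a full subcategory.

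Let $M$ be holonomic and put $N=\Psi(M)$.

\emph{Step 1: $N$ has cohomology of countable dimension, in degrees $[0,n]$.} By Fact \ref{fact},
$$H^j(N)=\operatorname{Tor}^A_{n-j}(\cS^*,M)=\Ext^j_{A^{op}}(\mathbb DM,\cS^*).$$
Now apply Theorem \ref{finite} for right modules.

\emph{Step 2: the cohomology of $N$ is finitely generated.} The functor $\Hom(M,-)$ on $\bD(A)$ commutes with countable direct sums of uniformly bounded complexes, because $M$ has a finite resolution by finitely generated projectives. The functor $\Psi'$ commutes with such sums as well. By Theorem \ref{morita}, so does $\Hom(N,-)\simeq\Hom(M,\Psi'(-))$.

Represent $N$ by a complex $P$ as above, and write $P$ as an increasing union of subcomplexes $P_k$ of finitely generated modules. Almost all components of the natural map $P\to\bigoplus_kP/P_k$ vanish in $\bD(\tA^{op})$. So for some $k$ the map $H(P_k)\to H(P)$ is onto, and the claim follows since $\tA$ is Noetherian.

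\emph{Step 3: $N$ is a holonomic module.} We have $\Psi'(\tA)\simeq\cS'[-n]$. Theorem \ref{morita} therefore gives isomorphisms of left $\tA$-modules
\begin{equation}\label{key}
H^j\RHom_{\tA^{op}}(N,\tA)\simeq\Ext^{j-n}_A(M,\cS'),
\end{equation}
natural in $M$. The right side vanishes for $j<n$. The left side vanishes for $j>n$, since $N$ lies in degrees $\ge0$ and $\tA$ has global dimension $n$. Hence $\Ext_A^j(M,\cS')=0$ for $j>0$, and $\RHom(N,\tA)=\Sol(M)[-n]$.

By Step 2, $N$ is a perfect complex. So $\Sol(M)$ is finitely generated, and biduality gives
$$\Ext^j_{\tA}(\Sol(M),\tA)=H^{j-n}(N),$$
which is zero for $j<n$. By Fact \ref{fact}(c), $\Sol(M)$ is holonomic, and $N=\mathbb D\Sol(M)$ is a holonomic module in degree zero.

\emph{Step 4: conclusion.} By symmetry $\Psi'$ also preserves holonomic modules, so $\Psi$ restricts to an equivalence between them. By \eqref{key}, $\Sol\simeq\mathbb D\Psi$ is an anti-equivalence. For a holonomic $\tA$-module $L$ we have
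$$\Hom_{\tA}(L,\Sol(M))=\Hom_{A\otimes\tA}(M\otimes L,\cS')=\Hom_A(M,\Hom_{\tA}(L,\cS')).$$
So $\Hom_{\tA}(-,\cS')$ is adjoint to the equivalence $\Sol$, and the unit of this adjunction, which is the evaluation map, is an isomorphism. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The first equality in Step 4 holds for every $\tA$-module $L$. It gives (a), with $\widetilde M=\Sol(M)$.

For (b), note that $A_{\tau+1}=A_\tau\simeq A_{-\tau}\simeq A_\tau^{op}$. One of $\pm\tau$ equals $b^2$ with $\Re b>0$. The functor $\Psi$ for the standard lattice $\L=\L^\vee$ then relates $\tau$ to $1/\tau$. These three transformations generate the action of $GL_2(\Z)$.
\end{proof}

\section{Quantum dilogarithm and change of charts}\label{sec:dilog}

From now on $b>0$. For $\beta>0$, Faddeev's quantum dilogarithm $\Phi_\beta$ is a meromorphic function, unimodular on $\R$, with
\begin{equation}\label{feq}
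\Phi_\beta(y-\bi\beta^{\pm1}/2)=(1+e^{2\pi\beta^{\pm1}y})\,\Phi_\beta(y+\bi\beta^{\pm1}/2).
\end{equation}
Its poles are the points $\bi\big(\tfrac12(\beta+\beta^{-1})+l\beta+l'\beta^{-1}\big)$ with $l,l'\in\Z_{\ge0}$, and its zeros are their negatives. Both $\Phi_\beta$ and $1/\Phi_\beta$ grow at most exponentially at the ends of horizontal strips. See \cite{Fa1,FG}.

\begin{Def}\label{seed}
A \emph{seed of full rank} $s$ consists of the following data.
\begin{itemize}
\item Operators $\hat u_s$, $u\in V$, on $\cH$, unitarily equivalent to those of Section \ref{sec:def}.
\item Linearly independent vectors $e_k\in\L$, $k\in J_0$, and positive rationals $d_k$ with $e_k^\vee:=e_k/d_k\in\L^\vee$.
\item For each $k$, real numbers $\gamma_{k1},\dots,\gamma_{kr_k}$, where $r_k\ge1$.
\end{itemize}
Put $\epsilon_{lk}=\w(e_l,e_k^\vee)$. To mutate at $k$, set
$$\beta=b\sqrt{d_k},\qquad y=(\hat e_k)_s/\sqrt{d_k},\qquad G(y)=\prod_j\Phi_\beta(y+\gamma_{kj}/\sqrt{d_k}).$$
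The seed $s'=\mu_ks$ has $\hat u_{s'}=G(y)^{-1}\hat u_sG(y)$, $e_k'=-e_k$ and $\gamma'_{kj}=-\gamma_{kj}$. For $l\ne k$,
$$e_l'=e_l+r_k[\epsilon_{lk}]_+e_k,\qquad\gamma'_{li}=\gamma_{li}+[\epsilon_{lk}]_+\textstyle\sum_j\gamma_{kj},$$
where $[x]_+=\max(x,0)$.
\end{Def}

For $r_k=1$ this is the mutation of \cite{FG}. In general it is a simultaneous mutation at $r_k$ copies of a vertex.

A cluster Poisson variety with a real central character gives such a seed whenever the mutable rows of its exchange matrix are independent. One divides its lattice by the kernel of the form, and the central character is recorded in the $\gamma_{kj}$. Frozen vertices contribute to $\L$ but not to $J_0$. An arbitrary cluster Poisson variety also gives such a seed after one adjoins variables conjugate to the centre, which amounts to integrating over central characters.

Each seed has its own tori $A_s,\tA_s$ and spaces $\cS_s\subset\cH\subset\cS_s'$. By \eqref{feq}, the formulas
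\begin{equation}\label{mut}
X^\l_{s'}=\frac{G(y+\bi\beta\,\w(\l,e_k^\vee))}{G(y)}X^\l_s,\qquad
\tX^\mu_{s'}=\frac{G(y+\bi\beta^{-1}\w(\mu,e_k))}{G(y)}\tX^\mu_s
\end{equation}
are rational in $X^{e_k}=e^{2\pi\beta y}$ and $\tX^{e_k^\vee}=e^{2\pi y/\beta}$ respectively. They identify the skew fields of fractions. The second formula is the mutation of the Langlands dual seed $(\L^\vee,e_k^\vee,d_k^{-1})$. Put
$$B=\bigcap_sA_s,\qquad\tB=\bigcap_s\tA_s,$$
where $s$ runs over all seeds obtained by mutations. Both algebras are stable under the antilinear anti-involution $*$ fixing the monomials. Using the whole dual lattice $\L^\vee$ in $\tB$ corresponds to the passage to the simply connected form in \cite{Ip1}.

Call $X_s^\l$ a \emph{cluster monomial} of $s$ if $\w(\l,e_k)\ge0$ for all $k$, and \emph{interior} if all these inequalities are strict. We use the same terms for $\tX_s^\mu$. Interior monomials exist because the $e_k$ are independent. By the quantum Laurent phenomenon \cite{BZ,GS}, cluster monomials lie in $B$, respectively $\tB$. For $r_k>1$, apply it to the seed with repeated vertices and specialize the central ratios.

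The powers of a cluster monomial $m$ form an Ore set in $B$. Indeed, any $a\in B$ is a finite sum of eigenvectors for conjugation by $m$. So $a$ is killed by a product of operators $x\mapsto mx-cxm$ with $c\neq0$, which gives $m^la\in Bm$ and $am^l\in mB$ for some $l$. If $m$ is interior, then $B[m^{-1}]=A_s$.

\begin{Def}
Let $\cS_{\cX,s}$ be the space of $f\in\cH$ such that $af$, computed in $\cS'_s$, lies in $\cH$ for all $a\in B\otimes\tB$. It carries the seminorms $\|af\|$.
\end{Def}

This is a $B\otimes\tB$-module containing $\cS_s$. The independence of such a space from the seed is part of the theory of \cite{FG}. We prove it directly in the form we need, without any density statement.

\begin{Lem}\label{step}
Let $s'=\mu_ks$, let $m=X_{s'}^\l$ be a cluster monomial of $s'$, and let $\mathbf m=e^{2\pi b\hat\l_{s'}}$ be the corresponding self-adjoint operator.

\textup{(a)} If $f$ is in the domain of $\mathbf m$, then $mf=\mathbf mf$ in $\cS'_s$.

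\textup{(b)} $\cS_{\cX,s}$ is contained in the domain of $\mathbf m$.

The same holds with $s$ and $s'$ exchanged, and for dual cluster monomials.
\end{Lem}

\begin{proof}
Put $\nu=\w(\l,e_k^\vee)\le0$. If $\nu=0$, then $\mathbf m=e^{2\pi b\hat\l_s}$ and there is nothing to prove. Otherwise put $h=-\beta\nu>0$. Choose a Schr\"odinger model $\cH=L^2(\R_y,\cH_0)$ in which $X_s^\l$ is the shift $T:f(y)\mapsto f(y-\bi h)$. By the Paley--Wiener theorem, the domain of $T$ is the Hardy space of the strip $-h<\Im y<0$. We have
$$\mathbf m=G^{-1}TG,\qquad m=TP,$$
where $P(y)=G(y)/G(y+\bi h)$ is a polynomial in $e^{2\pi\beta y}$.

(a) The function $G$ is holomorphic in the lower half-plane. So $\cS_s$ lies in the domain of $\mathbf m$, and $\mathbf m=m$ there. Since $m^*=m$, the claim follows by pairing $f$ with elements of $\cS_s$.

(b) Let $f\in\cS_{\cX,s}$ and $g(y)=e^{-\epsilon y^2}$. Both $gPf$ and $T(gPf)=g(y-\bi h)\,mf$ lie in $\cH$, so $gPf$ belongs to the Hardy space. Hence $Gf=G(y+\bi h)Pf$ continues meromorphically to the strip. The imaginary parts of its poles lie in
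$$\tfrac12(\beta+\beta^{-1})+\Z_{<0}\,\beta+\Z_{\ge0}\,\beta^{-1}.$$
Apply the same argument to $\tX^\mu_{s'}\in\tB$, where $\mu\in\L^\vee$ is a large positive multiple of $\l$. It shows that these imaginary parts also lie in
$$\tfrac12(\beta+\beta^{-1})+\Z_{\ge0}\,\beta+\Z_{<0}\,\beta^{-1}.$$
The two sets are disjoint because $\beta^2\notin\Q$. So $Gf$ has no poles in the strip.

Irrationality also shows that $G(y+\bi h)$ has no poles on the boundary lines. Therefore $g^2Gf$ is in the Hardy space, with $T(g^2Gf)=g(y-\bi h)^2G\,mf$. Letting $\epsilon\to0$ and using that $T$ is closed, we find that $Gf$ is in the domain of $T$.

To exchange $s$ and $s'$, replace $G$ by $G^{-1}$ and the lower half-plane by the upper one. For dual monomials, exchange $\beta$ and $\beta^{-1}$.
\end{proof}

\begin{Prop}\label{indep}
The module $\cS_\cX:=\cS_{\cX,s}$ does not depend on $s$.
\end{Prop}

\begin{proof}
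Let $s'=\mu_ks$ and $f\in\cS_{\cX,s}$. Write $a\cdot_sf$ and $a\cdot_{s'}f$ for the actions in $\cS_s'$ and $\cS'_{s'}$. By Lemma \ref{step}, they give the same element of $\cH$ when $a$ is a cluster monomial of $s$ or of $s'$.

Choose $m_0=X^{\l_0}$ with $\w(\l_0,e_k)=0$ and $\w(\l_0,e_l)>0$ for $l\ne k$. It is a cluster monomial of both seeds. Let $a\in B$, and decompose it according to the degree $\w(\cdot,e_k)$, which is preserved by \eqref{mut}. Expand the components of nonnegative degree in $A_s$ and the others in $A_{s'}$. For large $l$, this writes $m_0^la$ as a combination of cluster monomials of $s$ and $s'$. Since $a\cdot_sf\in\cS_{\cX,s}$, we get
$$m_0^l\cdot_{s'}(a\cdot_{s'}f)=m_0^l\cdot_s(a\cdot_sf)=m_0^l\cdot_{s'}(a\cdot_sf).$$
As $m_0$ is invertible on $\cS'_{s'}$, it follows that $a\cdot_{s'}f=a\cdot_sf$. The same holds for $\tB$. Thus $\cS_{\cX,s}\subset\cS_{\cX,s'}$ with the same action, and the reverse inclusion is symmetric.
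\end{proof}

Let $\cS'_\cX$ be the antidual of $\cS_\cX$, with $(a\eta)(f)=\eta(a^*f)$. Restriction gives $B\otimes\tB$-linear maps $\cS'_\cX\to\cS'_s$.

\begin{Lem}\label{local}
Let $m$ be an interior cluster monomial of $s$, or an interior dual one. For every $R$ and all large $l$, the operator $m^l$ maps $\cS_\cX$ continuously into the space $\cH[-R|z|]$ of the seed $s$. Moreover,
$$A_s\otimes_B\cS'_\cX\simeq\cS'_s\simeq\tA_s\otimes_{\tB}\cS'_\cX .$$
\end{Lem}

\begin{proof}
We treat $m\in B$, the other case being symmetric. By Lemma \ref{spaces}(c), the norm of $\cH[-R|z|]$ is dominated by finitely many seminorms $\|X_s^\l f\|$. For large $l$, each $X^\l_sm^l$ is a multiple of a cluster monomial. This proves the first statement.

For the second, we show that the kernel and cokernel of restriction are $m$-torsion. Any $\eta\in\cS'_s$ is continuous on some $\cH[-R|z|]$. So $f\mapsto\eta(m^lf)$ is an element of $\cS'_\cX$ that restricts to $m^l\eta$.

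Suppose next that $\eta\in\cS_\cX'$ vanishes on $\cS_s$. It is bounded by finitely many seminorms $\|a_if\|$, and these are dominated by the norm of some $\cH[-R|z|]$. For $f\in\cS_\cX$ and large $l$ independent of $f$, the vector $m^lf$ is a limit of elements of $\cS_s$ in that norm. Hence $m^l\eta=0$.
\end{proof}

\section{Langlands duality for cluster varieties}\label{sec:cluster}

\begin{proof}[Proof of Theorem \ref{commutant}]
Let $\Theta$ be a continuous endomorphism of $\cS_\cX$ commuting with $B$. Fix a seed $s$ with interior cluster monomials $m$ and $\widetilde m$. The restriction $\Theta:\cS_s\to\cS'_s$ commutes with $B[m^{-1}]=A_s$. By Proposition \ref{diag} it is given by an element $\widetilde a_s\in\tA_s$.

The seminorm $\|\Theta f\|$ is dominated by the norm of some $\cH[-R|z|]$. For $f\in\cS_\cX$ and large $l$, approximate $m^lf$ by elements of $\cS_s$ in this norm, as in Lemma \ref{local}. This gives $\Theta m^lf=\widetilde a_sm^lf$. Cancelling $m^l$, we get $\Theta f=\widetilde a_sf$ in $\cS_s'$ for all $f\in\cS_\cX$.

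For large $l$ the element $\widetilde c=\widetilde m^l\widetilde a_s$ lies in $\tB$, and $\widetilde m^l\Theta=\widetilde c$ on $\cS_\cX$. Restrict this identity to $\cS_{s'}$ for any other seed $s'$. It gives $\widetilde m^l\widetilde a_{s'}=\widetilde c$ in $\tA_{s'}$. So all the $\widetilde a_{s'}$ are the same element of the skew field, which therefore lies in $\tB$ and acts as $\Theta$. The converse inclusion is clear, and the roles of $B$ and $\tB$ are symmetric.
\end{proof}

Let $J\subset J_0$. Call $k\in J$ a \emph{sink} of $J$ if $\w(e_k,e_l)\ge0$ for all $l\in J$. Let $J(k)$ consist of $k$ and of those $l\in J$ for which the inequality is strict.

\begin{Def}[cf. \cite{GLSS}]
The \emph{sink-recurrent} pairs $(s,J)$ form the smallest class with the following properties.
\begin{itemize}
\item It contains the pairs with $J=\emptyset$.
\item It is closed under mutations at indices in $J$.
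\item It contains $(s,J)$ if $k$ is a sink of $J$ and it contains both $(s,J\setminus\{k\})$ and $(s,J\setminus J(k))$.
\end{itemize}
A seed is sink-recurrent if $(s,J_0)$ is.
\end{Def}

This condition depends only on the $\epsilon_{lk}$ and $r_k$ with indices in $J$. It is the same for the dual seed. Write $M_s=A_s\otimes_BM$.

\begin{Lem}\label{cover}
If the seed is sink-recurrent, there is a finite set of seeds such that every nonzero $B$-module $M$ has $M_s\ne0$ for some $s$ in this set.
\end{Lem}

\begin{proof}
Let $B_{s,J}$ be the localization of $B$ at the cluster monomials $X_s^\l$ with $\w(\l,e_l)=0$ for all $l\in J$. It is unchanged by mutations in $J$, and $B_{s,J_0}=B$, $B_{s,\emptyset}=A_s$. It contains every $X_s^\l$ with $\w(\l,e_l)\ge0$ for all $l\in J$. Inverting such a monomial gives $B_{s,J'}$, where $J'\subset J$ is the set on which equality holds.

Let $k$ be a sink of $J$, let $s'=\mu_ks$, and let $M\ne0$ be a $B_{s,J}$-module. By induction it suffices to show that $M$ has a nonzero localization over $B_{s,J\setminus\{k\}}$ or over $B_{s',J\setminus J(k)}$. Here we use that $e_l'=e_l$ for $l\in J\setminus\{k\}$.

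Choose $\l\in\L$ with $\nu=\w(\l,e_k^\vee)>0$ and $\w(\l,e_l)=0$ for $l\ne k$. The elements
$$x=X_s^\l,\qquad x'=X_{s'}^{-\l},\qquad z=X_s^{e_k}=X_{s'}^{e_k}$$
lie in $B_{s,J}$. Inverting $x$ gives $B_{s,J\setminus\{k\}}$, and inverting $zx'$ gives $B_{s',J\setminus J(k)}$. Put $\zeta=e^{\pi\bi\beta^2}$ and $c_j=e^{2\pi b\gamma_{kj}}>0$. By \eqref{feq} and \eqref{mut},
$$x'x=P(z):=\prod_j\prod_{l=0}^{\nu-1}(1+c_j\zeta^{-2l-1}z),\qquad xx'=P(\zeta^{2\nu}z),\qquad zx'=\zeta^{2\nu}x'z .$$

Suppose $M[x^{-1}]=0$. Then $\ker x$ is nonzero, stable under $z$, and killed by $P(z)$. So it contains an eigenvector $v$ of $z$ with eigenvalue $-c_j^{-1}\zeta^{2l+1}$ for some $j$ and some $l\ge0$. On $x'^{\,i}v$ the operator $xx'$ acts by a product of factors $1-c\,\zeta^{e}$ with $c>0$ and $e>0$. None of them vanishes, since $|\zeta|=1$ and $\zeta$ is not a root of unity. Hence $x'^{\,i}v\ne0$ for all $i$. These are eigenvectors of $z$ with nonzero eigenvalues, so $(zx')^iv\ne0$ for all $i$. Thus $M[(zx')^{-1}]\ne0$.
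\end{proof}

\begin{proof}[Proof of Theorem \ref{cluster}]
Localization is exact. So Lemma \ref{cover} shows that $B$ is Noetherian, and that a module has finite length if all its localizations do. The same holds for $\tB$.

Let $M$ be holonomic. It has a resolution by finitely generated free modules. Lemma \ref{local} therefore gives, for every seed $s$,
$$\tA_s\otimes_{\tB}\Ext^j_B(M,\cS'_\cX)=\Ext^j_B(M,\cS'_s)=\Ext^j_{A_s}(M_s,\cS'_s).$$
By the Main Theorem, the right side vanishes for $j>0$ and is holonomic for $j=0$. Hence $\Ext^j_B(M,\cS'_\cX)=0$ for $j>0$. Also $\Hom_B(M,\cS'_\cX)$ has finite length, and so it is a holonomic $\tB$-module.

Apply the same formula with $B$ and $\tB$ exchanged. It shows that the evaluation map
$$M\to\Hom_{\tB}(\Hom_B(M,\cS'_\cX),\cS'_\cX)$$
localizes at each $s$ to the evaluation map of $M_s$, which is an isomorphism. By Lemma \ref{cover} it is an isomorphism. The statement for $\tB$ is symmetric.
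\end{proof}

\section{Positive representations and remarks on Conjecture \ref{con}}\label{sec:pos}

\begin{proof}[Proof of Corollary \ref{sl2}]
Take $\L=\L^\vee=\Z\kappa\oplus\Z\varepsilon$ with $\w(\varepsilon,\kappa)=1$. Let $s$ have the single vector $e_1=\kappa$, with $d_1=1$, $r_1=2$ and shifts $\pm\l$. Let $s'=\mu_1s$, and put
$$K=X_s^{-\kappa},\qquad e=X_s^{\varepsilon},\qquad f=X_{s'}^{-\varepsilon-\kappa}.$$
By \eqref{mut}, $Ke=q^2eK$, $Kf=q^{-2}fK$, and
$$fe=qK+q^{-1}K^{-1}+2\cosh2\pi b\l,\qquad ef=q^{-1}K+qK^{-1}+2\cosh2\pi b\l .$$
These are the relations of $\cU_{q,\l}$ in the rescaled generators $e=2\sin(\pi b^2)E$ and $f=2\sin(\pi b^2)F$. Conjugating by one of the two factors of $G$ turns $e$ and $f$ into the two-term operators that define $\cP_\l$ in \cite{PT,Ip1}, up to a linear canonical transformation.

Decomposing by degree as in Proposition \ref{indep} shows that $A_s\cap A_{s'}$ has as a basis the cluster monomials $K^ie^j$ and $K^if^j$. Thus $B=\cU_{q,\l}$, and likewise $\tB=\cU_{\widetilde q,\l}$. The only index is a sink, so the seed is sink-recurrent. For $n=1$ every simple module over a quantum torus is holonomic, so the holonomic $B$-modules are exactly those of finite length. Now apply Theorems \ref{commutant} and \ref{cluster}.
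\end{proof}

For general simply-laced $\g$, the torus $\mathbb T^N_{\mathfrak q}$ of \cite{Ip1} and its modular dual are the algebras $A$ and $\tA$ for the standard lattice, with $n=l(w_0)$. Let $M$ be a module over the modified quantum group whose induction to $A$ is holonomic. By the Main Theorem, the space of homomorphisms from $M$ to $\cS'$ is a holonomic $\tA$-module. It has the same length as the induced module and determines it. Theorem \ref{commutant} also applies to the quiver of $\cU_q(\g)$ once variables conjugate to $\l$ are adjoined, that is, to the direct integral of the $\cP_\l$.

For a fixed $\l$, the exchange vectors in the standard quivers of \cite{Ip2,GS} satisfy positive linear relations. Interior cluster monomials then do not exist, and our localization argument does not apply. In rank one we avoided this by a mutation that makes two vertices parallel. Conjecture \ref{con} seems to require either such seeds in every type, or a Beilinson--Bernstein theorem for cluster charts. The analytic part, namely the equivalence on each chart, is supplied by the Main Theorem.

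\end{document}
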